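\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pen}{\mathrm{pen}}

\title{Near-Optimal Deterministic Document Exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that deterministic document exchange can be solved in polynomial time with a sketch that carries essentially one logarithmic factor per edit, where all previous solutions needed two. The result combines \emph{locally-consistent parsing}, which turns edits into substitutions once two strings are roughly aligned, with a new way of finding such a rough alignment.

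In this problem Alice holds a string $x$ of length $n$, and Bob holds a string $y$ within edit distance $k$ of $x$. Alice sends one message, the sketch, from which Bob must recover $x$. The optimal sketch size is $\Theta(k\log(n/k))$ bits, whereas the best deterministic polynomial-time protocols, from 2018, use $O(k\log^2(n/k))$ bits. Ours uses $O(k\log n\,(\log\log n)^5)$ bits, for every $k$ and every pair of strings. For $k\le n^{1-\Omega(1)}$, this is optimal up to a factor polynomial in $\log\log n$. When $k$ is polylogarithmic, the size drops to $O(k\log n\log\log n)$.

As a consequence, we obtain systematic binary codes that correct $k$ edits in polynomial time with the same redundancy.
\end{abstract}

\section{Introduction}

Two machines often hold slightly different versions of a file, and one of them must update the other without knowing where the versions differ. \emph{Document exchange} is the basic model of this task. Alice has a string $x$ of length $n$, and Bob has a string $y$ that differs from $x$ by at most $k$ insertions, deletions, and substitutions. Alice knows $k$, but nothing else about $y$. She sends a single \emph{sketch}, and Bob must output $x$. For $k\le n/4$, the sketch needs $\Omega(k\log(n/k))$ bits. Orlitsky~\cite{Orl91} showed that $O(k\log n)$ bits suffice if time exponential in $k$ is allowed, and left open whether short sketches are compatible with efficient algorithms.

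For randomized protocols, a long line of work~\cite{CPSV00,IMS05,Jow12,BZ16} ended with the optimal protocol of Haeupler~\cite{Hae19}. Deterministic protocols are harder to design, because they must succeed even if $y$ is chosen after seeing the sketch. This is also the guarantee that error-correcting codes require. Haeupler and Shahrasbi~\cite{HS21} survey the area.

\paragraph{Our results.}
In this article we remove the second logarithmic factor from deterministic document exchange, up to lower-order terms. The closest previous results are the following.

\begin{enumerate}
\item Belazzougui~\cite{Bel15} gave the first efficient deterministic protocol, with $O(k^2+k\log^2 n)$ bits.
\item Cheng, Jin, Li, and Wu~\cite[Thm.~1.1]{CJLW22}, and independently Haeupler~\cite{Hae19}, reduced the size to $O(k\log^2(n/k))$ bits. To our knowledge, this bound has not been improved since.
\item Size $O(k\log n)$ is known in two special cases. One is a uniformly random $x$, from which Cheng et al.~\cite[Thm.~1.4]{CJLW22} derive a non-systematic code. The other is a constant $k$, where time $n^{O(k)}$ is affordable~\cite{SGB20}. Recent codes that attain the Gilbert--Varshamov redundancy~\cite{GSY26} also assume a constant $k$.
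\end{enumerate}

We add two results to this picture.

\begin{enumerate}
\item We give a deterministic protocol that works for all strings over a polynomial alphabet, runs in time $n^{O(1)}$ with an exponent independent of $k$, and sends
\[
O\big(k\log n\cdot\min\{(\log\log n)^5,\ \log k+\log\log n\}\big)
\]
bits (Theorem~\ref{thm:main}).
\item We obtain systematic binary codes for $k$ edits with this redundancy and with polynomial-time encoding and decoding (Corollary~\ref{cor:codes}).
\end{enumerate}

Table~\ref{tab:results} compares the bounds. We do not reach the exact optimum, since a factor polynomial in $\log\log n$ remains. Also, our bound is stated in terms of $\log n$, so the earlier one is still better when $\log(n/k)$ is below roughly $\sqrt{\log n}$.

\begin{table}[t]
\centering
\begin{tabular}{l|c|c}
Source & Sketch size (bits) & Time\\
\hline
Lower bound & $\Omega(k\log(n/k))$ & \\
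Orlitsky~\cite{Orl91} & $O(k\log n)$ & $n^{O(k)}$\\
Belazzougui~\cite{Bel15} & $O(k^2+k\log^2 n)$ & $n^{O(1)}$\\
Cheng et al.~\cite{CJLW22}, Haeupler~\cite{Hae19} & $O(k\log^2(n/k))$ & $n^{O(1)}$\\
\hline
Theorem~\ref{thm:main} & $O(k\log n\,(\log\log n)^5)$ & $n^{O(1)}$\\
Theorem~\ref{thm:main} & $O(k\log n\,(\log k+\log\log n))$ & $n^{O(1)}$\\
\hline
\end{tabular}
\caption{Deterministic one-way protocols for document exchange.}
\label{tab:results}
\end{table}

\paragraph{Techniques.}
The previous protocols follow a scheme of Irmak, Mihaylov, and Suel~\cite{IMS05}. Bob knows all but $O(k)$ of the blocks of $x$ of some length $N$, and a message of $O(k\log n)$ bits lets him halve $N$. We recall this step in Section~\ref{sec:drafts}. Each halving pays again for locating the $k$ errors, which explains the second logarithm. We will go from block length $N$ to about $N^{7/8}$ with only $(\log\log n)^{O(1)}$ such payments.

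Our starting point is the property that Christiansen et al.~\cite{CEKNP21} exploit to build compressed indexes: in a locally-consistent parsing~\cite{SV94,MSU97}, equal fragments are cut in the same way except near their ends, so each special position of a text affects only $O(1)$ blocks. Their special positions form a string attractor, whereas ours are the edits. Parsings of this kind have been used in randomized protocols~\cite{CPSV00,Jow12}. In Section~\ref{sec:parsing} we use one to describe each block of $x$ by a vector of about $N^{1/8}$ \emph{slots}, which does not change under small shifts. If Bob knew roughly which window of $y$ corresponds to each block, he could guess all but $O(k)$ slots, and a Reed--Solomon code would correct the rest.

Finding those windows is the main difficulty, and Section~\ref{sec:selection} is devoted to it. Every block in a long stretch may contain edits, so exact matches are of no help. Moreover, $x$ may be nearly periodic, so a wrong window can look almost right. We split the error of a window into \emph{noise}, which is caused by the edits and is adversarial, and \emph{bias}, which is the difference between two windows of $x$. Alice knows all the possible biases, and there are only polynomially many. She can thus choose signed counters~\cite{AMS99,CCF04} under which large biases are visible and the biases of different blocks are nearly orthogonal. Together with an explicit expander, these counters let Bob discard the windows with a large bias at a cost of only $O(k)$ bits. A few exact corrections then remove the bias that is left. Section~\ref{sec:protocol} assembles the protocol.

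\section{Basic Concepts}\label{sec:basics}

\paragraph{Conventions.}
We assume that $1\le k\le n$, that both parties know $n$ and $k$, and that $n$ exceeds a large constant. Logarithms are binary. We let $L$ be the power of two with $\log n\le L<2\log n$, and $\ell=\log L$. When we say that ``a message lets Bob'' do something, the message depends only on $x$, $n$, and $k$, and both parties work in deterministic polynomial time. The sketch is the concatenation of all the messages, so there is no interaction. We write $H(\cdot,\cdot)$ for the Hamming distance.

\paragraph{Strings and alignments.}
The alphabet has size $n^{O(1)}$. Positions start at $0$, and $z[i\dd j)$ is the fragment $z[i]\cdots z[j-1]$. We pad $x$ and $y$ infinitely in both directions with one fixed symbol. The \emph{blocks} of length $N$ are the fragments $x[uN\dd (u+1)N)$ with $0\le uN<n$.

For the analysis we fix an \emph{alignment}. This is a monotone path in $\mathbb{Z}^2$ through $(0,0)$ and $(n,|y|)$, with at most $k$ steps that are edits, all between those two points. Every other step goes from a point $(i,j)$ with $x[i]=y[j]$ to $(i+1,j+1)$. An edit that starts at $(i,j)$ has position $i$ in $x$ and position $j$ in $y$. The \emph{displacement} $j-i$ changes only at edits, and by at most $1$. A fragment of either string that contains no edit position is a copy of a fragment of the other.

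\paragraph{Fingerprints.}
A Karp--Rabin fingerprint~\cite{KR87} evaluates a sequence, seen as a polynomial, at a point of a prime field of size $n^{O(1)}$. Given $n^{O(1)}$ pairs of distinct sequences of equal polynomial length, Alice can try all the points and find one that separates every pair. The point and each fingerprint take $O(L)$ bits. Her first message specifies a fingerprint $\kappa$, with values of $w=O(L)$ bits, $w\ge2$, that separates all distinct equal-length substrings of the padded $x$ of length at most $10n$. Substrings of $y$ may still collide.

\paragraph{Syndromes.}
Consider vectors of polynomial length over a large enough field of polynomial size. The $2t$ Reed--Solomon checks of a vector form its \emph{syndrome}. Distinct vectors with equal syndromes are at distance more than $2t$, and a vector can be computed in polynomial time from its syndrome and any vector within distance $t$. Splitting long entries into field elements gives the following standard fact.

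\begin{lemma}\label{lem:rs}
Let Alice hold a vector of $n^{O(1)}$ entries of $b$ bits each, and let Bob hold a vector that differs from it in at most $t$ entries. Then a message of $O(t(b+L))$ bits lets Bob recover Alice's vector.
\end{lemma}

\paragraph{Expanders.}
An \emph{$(s,\epsilon)$-expander} of degree $R$ is a simple bipartite graph where every left vertex has $R$ neighbors, and every set $V$ of at most $s$ left vertices has a neighborhood $\Gamma(V)$ of size at least $(1-\epsilon)R|V|$. We call the right vertices \emph{buckets}.

\begin{lemma}[{\cite[Thm.~7.3]{CRVW02}, as stated in \cite[Sec.~2.1]{BGIKS08}}]\label{lem:crvw}
For $1\le s\le n$ and $\epsilon>0$, one can build in polynomial time an $(s,\epsilon)$-expander with $n$ left vertices, degree $R=2^{O(\log^3((\log n)/\epsilon))}$, and at most $sR/\epsilon^{O(1)}$ buckets.
\end{lemma}

\paragraph{Choosing tables deterministically.}
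Suppose that a table has polynomially many independent random entries, each from a range of polynomial size. Suppose also that it must avoid polynomially many bad events, whose probabilities add up to less than $1$ and can be computed in polynomial time after fixing any prefix of the table. Then Alice can find a good table by the method of conditional probabilities: she fixes the entries in order without ever increasing the sum. We will use this with $O(n^4)$ events of probability at most $n^{-6}$ each.

\section{Drafts}\label{sec:drafts}

We measure Bob's progress as follows, where $c_0$ is the absolute constant that arises in the proof of Lemma~\ref{lem:fill}.

\begin{definition}
An \emph{$N$-draft} is a string of length $n$ that agrees with $x$ on all but at most $c_0k$ blocks of length $N$.
\end{definition}

Any string of length $n$ is an $N$-draft if $N\ge n$. The next two lemmas are essentially from previous work~\cite{IMS05,CJLW22,Hae19}.

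\begin{lemma}\label{lem:fill}
Consider a family of fragments of $x$ that cover $[0\dd n)$ and have lengths in $[S\dd 5S]$, where $S\le 2n$. Assume that at most $12$ of them start in any interval of length $S$. Given the position, length, and fingerprint $\kappa$ of each fragment, Bob can compute an $S$-draft.
\end{lemma}
\begin{proof}
Bob assigns as many fragments as possible to fragments of $y$ with the same length and fingerprint that start within distance $k$. He allows at most $12$ of the assigned fragments of $y$ to start in each interval $[iS\dd(i+1)S)$. This is a bipartite matching problem with capacities.

All but $O(k)$ fragments of the family contain no edit, and assigning them to their copies in $y$ is feasible. Indeed, the copies that start in one interval overlap pairwise, so they have the same displacement, and thus their originals start in one interval of length $S$. Therefore, Bob leaves $O(k)$ fragments unassigned.

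By the capacities, only $O(k)$ assigned fragments of $y$ contain an edit. Each of the others is a substring of $x$ with the right fingerprint, so it is correct. Bob fills each position from any assigned fragment that covers it. A position can be wrong only if it lies in one of the $O(k)$ unassigned or incorrect fragments, and each of these meets at most $6$ blocks.
\end{proof}

\begin{lemma}\label{lem:halve}
Let $2\le N<2n$ be a power of two. If Bob has an $N$-draft, then a message of $O(kL)$ bits lets him compute an $(N/2)$-draft.
\end{lemma}
\begin{proof}
The draft gives the fingerprints of all but $2c_0k$ blocks of length $N/2$. Bob corrects them with Lemma~\ref{lem:rs} and applies Lemma~\ref{lem:fill}.
\end{proof}

\section{Locally-Consistent Parsing}\label{sec:parsing}

In this section we fix a power of two $N$ with $L^8\le N<2n$, and we set
\[
S=N/2^{\lfloor(\log N)/8\rfloor},\qquad M=N/S+1,\qquad \Delta=\lfloor N^{1/4}\rfloor,\qquad r=\lfloor S/(8w)\rfloor.
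\]
Note that $M\le\Delta\le S\le N/8$. Our aim is to reduce the step from an $N$-draft to an $S$-draft to the correction of substitutions.

\subsection{Cuts}

We parse a padded string $z$ with the ruling-set construction of Awerbuch et al.~\cite{AGLP89}. Periodic regions are set aside, as in string synchronizing sets~\cite{KK19}.

\begin{definition}
The \emph{gram} at position $i$ is $z[i\dd i+2r)$, and $i$ is \emph{aperiodic} if its gram has no period of length at most $r$. The \emph{label} of $i$ is the fingerprint $\kappa$ of its gram. Let $C_0$ be the set of aperiodic positions. For $b=1,\dots,w$, we obtain $C_b$ from $C_{b-1}$ by removing every position whose label has $b$th bit $1$ and that is within distance $r$ of a position of $C_{b-1}$ whose label has $b$th bit $0$. The \emph{cuts} of $z$ are the elements of $C_w$.
\end{definition}

\begin{lemma}\label{lem:cuts}
The cuts have the following properties.
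\begin{enumerate}
\item[(a)] Whether $i$ is a cut depends only on $z[i-S/4\dd i+S/4)$.
\item[(b)] The cuts of $x$ are more than $r$ apart.
\item[(c)] If $z$ has no cut in $[g-2S\dd g+2S)$, then the grams that start in $[g-3S/2\dd g+3S/2)$ have a common shortest period $\pi\le r$, which is also a period of their union.
\end{enumerate}
\end{lemma}
\begin{proof}
Each round looks at distance $r$, and $wr+2r\le S/4$; this proves (a). Two cuts within distance $r$ have equal labels, since otherwise one of them would have been removed. In $x$ they then have equal grams, so they are not aperiodic. This proves (b).

For (c), a position removed in a round has a survivor of that round within distance $r$. Hence every aperiodic position has a cut within distance $wr\le S/8$, and all the grams in the statement have a period at most $r$. Two consecutive such grams overlap in $2r-1$ symbols, so they have the same shortest period by the Periodicity Lemma~\cite{FW65}.
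\end{proof}

\subsection{Slots}

We call the blocks of length $N$ \emph{nodes}, and identify the node $x[uN\dd(u+1)N)$ with $u$. Each node has an \emph{offset} $o_u\in[0\dd S)$. Alice chooses it so that no cut of $x$ in $[uN-4S\dd uN+N+4S)$ is within distance $2\Delta$ of a position congruent to $uN-o_u$ modulo $S$. By Lemma~\ref{lem:cuts}(b), this forbids $O(\Delta N/r)=O(LN^{3/8})<S$ offsets, so she can take the smallest one that remains.

\begin{definition}\label{def:slots}
Given a string $z$, a node $u$, and a position $p$, we define $M$ \emph{slots} with \emph{grid points} $g_i=p-o_u+iS$, for $0\le i<M$. Each slot has an \emph{anchor} $a_i$, a \emph{period} $\pi_i$, a \emph{context}, and a \emph{link}.
\begin{itemize}
\item If $z$ has a cut in $[g_i-2S\dd g_i+2S)$, we have a \emph{cut slot}. Then $a_i$ is the first such cut, $\pi_i=0$, and the context is $z[a_i-2S\dd a_i+3S)$. The link is $a_i-a_j$, where $j<i$ is the previous cut slot, or $0$ if there is none.
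\item Otherwise, we have a \emph{periodic slot}. Then $\pi_i$ is the period given by Lemma~\ref{lem:cuts}(c), $a_i$ is the position in $[g_i\dd g_i+\pi_i)$ with the lexicographically smallest gram, and the context is $z[a_i-r\dd a_i+S)$. The link is $(a_i-a_{i-1})\bmod\pi_i$, or $0$ if $i=0$.
\end{itemize}
The \emph{value} of a slot consists of its period, the fingerprint $\kappa$ of its context, and its link. We write $X_{u,p}$ and $Y_{u,p}$ for the vectors of the $M$ values when $z=x$ and $z=y$, respectively, and we set $Z_u=X_{u,uN}$.
\end{definition}

The anchor of a periodic slot is unique because $\pi_i$ is a shortest period. A value takes $O(L)$ bits, and every context contains $z[g_i\dd g_i+S)$. Values include no absolute positions, which is what lets them tolerate shifts. The \emph{header} of node $u$ consists of $o_u$ and of the anchors of slot $0$ and of the first cut slot (if any) of $Z_u$.

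\begin{lemma}\label{lem:header}
If Bob has an $N$-draft, then a message of $O(kL)$ bits lets him recover all the headers, and guess the vectors $Z_u$ correctly for all but $3c_0k$ nodes. If he later learns all the vectors $Z_u$, he can compute an $S$-draft.
\end{lemma}
\begin{proof}
The header of $u$ and the vector $Z_u$ depend only on node $u$ and its two neighbors. The draft thus gives both of them for all but $3c_0k$ nodes, and Lemma~\ref{lem:rs} corrects the headers.

Now suppose Bob knows $Z_u$. The anchors of the cut slots follow from the header and the links. The anchor of a periodic slot $i\ge1$ is the only position in $[g_i\dd g_i+\pi_i)$ that is congruent to $a_{i-1}$ plus the link modulo $\pi_i$. Hence Bob knows the position, length, and fingerprint of every context. The contexts cover $[0\dd n)$, and each one starts in $[g_i-4S\dd g_i)$. So at most $12$ start in any interval of length $S$, and Lemma~\ref{lem:fill} applies.
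\end{proof}

\subsection{From edits to substitutions}

The \emph{window} of a position $p$ of $y$ is $[p-N\dd p+2N)$, and $e(p)$ is the number of edits whose position in $y$ lies in it. A slot of $Y_{u,p}$ is \emph{fragile} if $y$ has a cut within distance $\Delta$ of $g_i-2S$ or $g_i+2S$. The \emph{penalty} $\pen(u,p)$ is the number of fragile slots, which Bob can compute.

\begin{lemma}\label{lem:transfer}
Suppose that every point $(i,j)$ of the alignment with $j$ in the window of $p$ satisfies $|(j-i)-(p-q)|\le\Delta$. Then
\[
H(Y_{u,p},X_{u,q})\le 3\big(12\,e(p)+\pen(u,p)\big).
\]
If, in addition, $q=uN$, then $\pen(u,p)\le 12\,e(p)$.
\end{lemma}
\begin{proof}
Call slot $i$ of $Y_{u,p}$ \emph{intact} if $y[g_i-6S\dd g_i+6S)$ contains no edit, and \emph{clean} if it is intact and not fragile. At most $12\,e(p)$ slots are not intact. For an intact slot, that fragment is a copy of a fragment of $x$. Under this copy, the $i$th grid point of $X_{u,q}$ corresponds to $g_i+\delta_i$, with $|\delta_i|\le\Delta$. Consecutive intact slots have the same $\delta_i$ because their fragments overlap.

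If $q=uN$, an intact slot cannot be fragile. Otherwise, by Lemma~\ref{lem:cuts}(a), $x$ would have a cut within distance $2\Delta$ of its own grid, which the choice of $o_u$ excludes. This proves the second claim.

In a clean slot, moving the grid point from $g_i$ to $g_i+\delta_i$ does not change the set of cuts it sees. Thus slot $i$ has the same type in both vectors. If it is a cut slot, the two anchors correspond under the copy. If it is periodic, the two periodic fragments given by Lemma~\ref{lem:cuts}(c) overlap in at least $2S$ positions, so the periods are equal and the anchors correspond modulo $\pi_i$. In both cases the contexts are equal.

It remains to compare the links. For a clean periodic slot $i$, they agree if $i=0$ or slot $i-1$ is clean; here we use that two consecutive periodic slots have the same period. For a clean cut slot $i$, they agree if all the slots back to the previous cut slot are clean, or all those back to slot $0$ when there is no previous one. Hence each slot that is not clean accounts for at most three mismatches: itself, the next slot, and the next cut slot.
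\end{proof}

If $k\le\Delta$, the lemma applies with $p=q=uN$ to every node. Since every edit lies in at most three of these windows, we obtain the following.

\begin{corollary}\label{cor:smallk}
If $k\le\Delta$, then $\sum_u H(Y_{u,uN},Z_u)=O(k)$.
\end{corollary}

For larger $k$, Bob has to choose a window for each node. He will consider only choices that do not reuse any part of $y$ too often.

\begin{definition}\label{def:plan}
A \emph{plan} gives each node $u$ a vector $Y_u$. This is either $Y_{u,p}$ for some $p\in[0\dd|y|]$, with penalty $\pen(u,p)$, or a fixed \emph{blank} vector, with penalty $M$. The positions $p$ must increase by at least $N/2$ from each non-blank node to the next, and the total penalty must be at most $60k$. The \emph{shadows} of node $u$ are the vectors in $\X_u=\{X_{u,q}: q\in[0\dd n]\}$.
\end{definition}

\begin{lemma}\label{lem:plans}
Every plan satisfies $\sum_u\min_{X\in\X_u}H(Y_u,X)=O(k)$, and some plan satisfies $\sum_u H(Y_u,Z_u)=O(k)$.
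\end{lemma}
\begin{proof}
Consider any plan. Its windows cover each position at most $6$ times, so the values $e(p)$ add up to at most $6k$. A blank vector is within distance $M$, its penalty, of any shadow. If $e(p)>\Delta$, then $Y_{u,p}$ is within distance $M<e(p)$ of any shadow. If $e(p)\le\Delta$, we apply Lemma~\ref{lem:transfer} to a point $(q,p)$ of the alignment with $q\in[0\dd n]$. Adding up proves the first claim.

For the second, let $e_u$ be the number of edits whose position in $x$ is in $[uN-2N\dd uN+3N)$, so that $\sum_u e_u\le5k$. If $e_u>\Delta$, we make $u$ blank; its penalty and its distance to $Z_u$ are at most $M<e_u$. Otherwise, we choose $p\in[0\dd|y|]$ such that $(uN,p)$ is on the alignment. Then $e(p)\le e_u$, and Lemma~\ref{lem:transfer} applies with $q=uN$. It gives penalty at most $12e_u$ and distance at most $72e_u$ to $Z_u$. The chosen positions increase by at least $N-\Delta\ge N/2$, so we have a plan.
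\end{proof}

\section{Selecting the Windows}\label{sec:selection}

We now show how Bob can recover the vectors $Z_u$. Strings play no further role here, so we isolate the properties that we need.

\begin{definition}\label{def:selection}
A \emph{selection problem} has at most $n$ nodes and concerns vectors of $M$ entries, called slots, of $O(L)$ bits each. For each node $u$, Alice knows a \emph{target} $Z_u$ and a set $\X_u\ni Z_u$ of at most $n+1$ shadows. An \emph{estimate} gives a vector to each node, and it is \emph{wrong} at $u$ if that vector is not $Z_u$. Bob has a family of estimates called plans. For some constant $c\ge1$, the following holds.
\begin{enumerate}
\item[(S1)] Every plan $Y$ satisfies $\sum_u\min_{X\in\X_u}H(Y_u,X)\le ck$.
\item[(S2)] Some plan $Y^*$ satisfies $\sum_u H(Y^*_u,Z_u)\le ck$.
\item[(S3)] Given $t$ and an integer score $f$ computable in polynomial time, Bob can find in polynomial time a plan $Y$ and a set $V$ of at most $t$ nodes that maximize $\sum_{u\in V}f(u,Y_u)$.
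\item[(S4)] Bob knows an estimate that is wrong at no more than $ck$ nodes.
\end{enumerate}
\end{definition}

For a vector $Y$ at node $u$, let $X\in\X_u$ be its nearest shadow, with ties broken in a fixed way. The \emph{noise} of $Y$ is $A=H(Y,X)$, and its \emph{bias} is $T=H(X,Z_u)$. Thus $|H(Y,Z_u)-T|\le A$, and the target has zero noise and bias. When an estimate is understood, $A_u$ and $T_u$ refer to its vector at $u$. Bob knows neither quantity.

We use the parameters
\[
K=2^{c_1\ell^3}\qquad\text{and}\qquad E_0=K^{100},
\]
where $c_1$ is a large constant multiple of $4$ that we fix in Lemma~\ref{lem:level}. Throughout the section we assume $E_0\le M\le k^{2/3}$. In particular, $ML^3\le k$, so Alice can afford to send tables with one entry per slot.

\subsection{Nodes with few errors}

We first decode exactly the nodes for which $Y^*$ has few errors. Separating the target from a short list of alternatives is reminiscent of syndrome compression~\cite{SGB20}; here the list comes from the shadows.

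\begin{lemma}\label{lem:light}
A message of $O(kL\ell^3)$ bits lets Bob compute an estimate $B$ that has total noise at most $3ck$ and is wrong at no more than $t_0=\lfloor2ck/E_0\rfloor$ nodes.
\end{lemma}
\begin{proof}
We perform one round for each $d=1,2,4,\dots,E_0$. Round $d$ starts from an estimate that is wrong at no more than $4ck/d$ nodes. For $d=1$ this is (S4).

Consider the syndrome of $Z_u$ formed by $4d$ checks. For each shadow, at most one vector within distance $2d$ of it has this syndrome. Alice computes these vectors, and chooses one fingerprint function that, for all $u$, separates $Z_u$ from those of them that differ from $Z_u$. The \emph{signature} of $u$ is the syndrome together with the fingerprint of $Z_u$; it takes $O(dL)$ bits. Alice sends the function, and Lemma~\ref{lem:rs} lets Bob recover all the signatures with $O(kL)$ bits.

We say that a vector $Y$ at $u$ \emph{decodes} if some vector within distance $d$ of $Y$ has the signature of $u$. If $H(Y,Z_u)\le d$, then $Y$ decodes to $Z_u$. If $Y$ has noise at most $d$ and decodes, the result is within distance $2d$ of a shadow, so it is also $Z_u$.

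Bob finds the plan in which most vectors decode, and replaces those vectors by their decodings. By (S2), at most $ck/d$ vectors do not decode. By (S1), at most $ck/d$ have noise above $d$. The new estimate is thus wrong at no more than $2ck/d$ nodes, as the next round requires. Decoding adds at most $d$ to the noise of a wrong node, so the total noise is at most $3ck$. There are $O(\log E_0)=O(\ell^3)$ rounds.
\end{proof}

\begin{definition}
An estimate is \emph{tidy} if it is obtained from $B$ by replacing the vectors of at most $t_0$ nodes with those of a single plan. For a \emph{cap} $E$ and a \emph{rate} $\rho\le1$, the \emph{potential} of an estimate $W$ is
\[
\Phi_{E,\rho}(W)=\sum_u\min\{E,\ \rho\cdot H(W_u,Z_u)\}.
\]
\end{definition}

The next lemma is immediate from Lemma~\ref{lem:light} and (S1)--(S3). For $W^*$, we replace the wrong vectors of $B$ with those of $Y^*$.

\begin{lemma}\label{lem:tidy}
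A tidy estimate has total noise at most $4ck$ and is wrong at no more than $2t_0$ nodes. Some tidy estimate $W^*$ satisfies $\sum_uH(W^*_u,Z_u)\le ck$. Bob can minimize, over the tidy estimates, any sum of per-node costs that he can compute.
\end{lemma}

Note that $B$ is tidy and $\Phi_{E_0,1}(B)\le t_0E_0\le 2ck$. We will keep the potential of a tidy estimate at most $25ck$ while we increase the cap up to $M$. We alternate two operations: one doubles the rate, and the other raises the cap polynomially but lowers the rate.

\subsection{Doubling the rate}

\begin{lemma}\label{lem:double}
Let $E\le M^2$ and $\rho\le 1$ be powers of two, with $E\ge1$ and $\rho\ge1/n$. Suppose Bob has a tidy estimate $W$ with $\Phi_{E,\rho/2}(W)\le25ck$. Then a message of $O(kL)$ bits lets him compute a tidy estimate $W'$ with $\Phi_{E,\rho}(W')\le25ck$.
\end{lemma}
\begin{proof}
Consider a random table that keeps each slot with probability $\rho$, and sends each kept slot to one of $E$ cells chosen uniformly. Take a shadow that differs from its target in $T$ slots, and let $h$ be the number of cells that receive one of these slots. We claim that, for a suitable $P=O(L)$, with probability at least $1-n^{-6}$,
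\begin{equation}\label{eq:cells}
\tfrac14\min\{E,\rho T\}-P\ \le\ h\ \le\ \min\{E,\,2\rho T+P\}.
\end{equation}
The upper bound is a Chernoff bound on the number of kept slots. For the lower bound, while fewer than $E/2$ cells are hit, each slot hits a new cell with probability at least $\rho/2$. So $h$ dominates $\min\{E/2,\mathrm{Bin}(T,\rho/2)\}$, and a Chernoff bound applies again. The number of cells hit evolves as a Markov chain, which makes the conditional probabilities computable. Hence Alice finds a table that satisfies Eq.~\eqref{eq:cells} for all the shadows.

The \emph{view} of a vector lists, for each cell, a fingerprint of the slots sent to that cell. Alice chooses the fingerprint so that it has no collision between a target and one of its shadows in any cell. She sends it together with the table. Let $v_u(Y)$ be the Hamming distance between the views of $Y$ and $Z_u$. Then $v_u(Y)\le H(Y,Z_u)$. Also, $v_u(Y)$ differs from the value $h$ of the nearest shadow by at most the noise of $Y$.

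Only wrong nodes contribute to the sums below, and $t_0P=o(k)$. By the upper bound in Eq.~\eqref{eq:cells},
\[
\sum_u v_u(W_u)\ \le\ 4\,\Phi_{E,\rho/2}(W)+3\sum_uA_u+2t_0P\ =\ O(k).
\]
Thus Lemma~\ref{lem:rs} lets Bob recover the views of all the targets. He can now evaluate $v_u$, and he chooses the tidy $W'$ that minimizes $\sum_uv_u(W'_u)$. Comparing with $W^*$, the minimum is at most $ck$. By the lower bound in Eq.~\eqref{eq:cells}, with the noise now referring to $W'$,
\[
\Phi_{E,\rho}(W')\ \le\ 4\sum_uv_u(W'_u)+5\sum_uA_u+8t_0P\ \le\ 25ck. \qedhere
\]
\end{proof}

\subsection{Raising the cap}

Fix a power of two $E$ with $E_0\le E<M$. We consider the \emph{thresholds} $\tau_j=EL^{j-1}$ for $0\le j\le j^*$, where $j^*\le L$ is the largest index with $\tau_{j^*}\le E^{1.1}$. Note that $\tau_j\le k$. At level $j$, Bob will get rid of most of the biases above $K\tau_j$. There are up to $L$ levels, so we cannot afford Lemma~\ref{lem:rs} at each of them. We use two other tools instead.

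The first is a short vector of signed counters. A unit of noise moves it by $O(1)$, a large bias moves it a lot, and moderate biases of different nodes mostly cancel.

\begin{lemma}\label{lem:counters}
Let $\tau=\tau_j$ with $j\ge1$, and set $J=\tau/\sqrt K$ and $\theta=\tau K^{1/4}/40$. With a message of $O(ML)$ bits, Alice can specify maps $F_u$ from vectors to $[-M\dd M]^J$ with the following properties. For a shadow $X\in\X_u$, we write $T=H(X,Z_u)$ and $D=F_u(Z_u)-F_u(X)$.
\begin{enumerate}
\item[(a)] $\|F_u(Y)-F_u(Y')\|_1\le2H(Y,Y')$ for all vectors $Y$ and $Y'$.
\item[(b)] If $T>K\tau$, then $\|D\|_1\ge\theta$.
\item[(c)] If $T\le K\tau$, then $\|D\|_2^2\le2T+E^{0.6}$.
\item[(d)] If $D$ and $D'$ come from shadows of distinct nodes, both with $T\le K\tau$, then $|\langle D,D'\rangle|\le E^{0.6}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A first table sends each slot to one of $J$ counters. Call the slots where a shadow differs from its target its \emph{defects}. We have $K\tau/J=K^{3/2}$, which exceeds every power of $L$. By Chernoff bounds, Alice can choose the table so that each counter receives at most $2K^{3/2}$ defects of every shadow with $T\le K\tau$, and at least $K^{3/2}/2$ defects of every shadow with $T>K\tau$.

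A second table gives each slot $i$ a uniform vector $\beta_i$ of $O(L)$ bits. The \emph{sign} of value $a$ in slot $i$ of node $u$ is $(-1)^{\langle\beta_i,(1,u,a)\rangle}$, where $(1,u,a)$ is written in binary. Signs are uniform, independent across slots, and pairwise independent within a slot. Each coordinate of $F_u(Y)$ is the sum of the signs of the values $Y[i]$ over the slots $i$ sent to that counter. Property (a) is then clear.

The coordinates of $D$ are independent. A coordinate with $m$ defects is a sum of $m$ independent terms, each equal to $0$, $2$, or $-2$ with probabilities $\frac12$, $\frac14$, and $\frac14$. Its second moment is $2m$ and its fourth moment is at most $12m^2$. By the Paley--Zygmund inequality, its absolute value is at least $\sqrt m$ with probability at least $1/12$. Thus, if $T>K\tau$, then with probability $1-e^{-\Omega(J)}$ at least $J/24$ coordinates have absolute value at least $K^{3/4}/\sqrt2$. This gives (b).

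For (c) and (d), the expectation of $\|D\|_2^2$ is $2T$, and that of $\langle D,D'\rangle$ is $0$ by the pairwise independence. Both are sums of $J$ independent terms of absolute value at most $16K^3$. By Hoeffding's inequality, they deviate from their expectations by at most $K^4\sqrt J\le E^{0.04+0.55}$, except with probability $e^{-\Omega(K^2)}$.

There are $O(n^4)$ bad events. Their conditional probabilities are computed by a dynamic program that scans the slots counter by counter, keeping the running total and the one or two current partial sums. So Alice can also fix the second table.
\end{proof}

The second tool lets many nodes share their counters. Its proof is the grouping argument from sparse recovery with expanders~\cite{BGIKS08}.

\begin{lemma}\label{lem:clear}
Let the nodes be the left vertices of a $(2s,\epsilon)$-expander of degree $R$, with $\epsilon<1/16$. Give them weights in $[0,1]$ that add up to at most $s$. Call a node \emph{clear} if, in more than half of its buckets, the other adjacent nodes have total weight less than $1$. Then at most $16\epsilon s$ nodes are not clear.
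\end{lemma}
\begin{proof}
Let $V$ be a set of $m\le s$ nodes that are not clear. It suffices to show that $m\le16\epsilon s$. By expansion, at most $2\epsilon Rm$ edges leaving $V$ end in buckets with two or more neighbors in $V$. Therefore, at least $Rm/4$ buckets of $\Gamma(V)$ receive weight at least $1$ from nodes outside $V$.

Sort the nodes outside $V$ by decreasing weight, and split them into groups $V_1,V_2,\dots$ of $s$ nodes each (the last may be smaller). The expansion of $V\cup V_i$ shows that at most $2\epsilon Rs$ edges join $V_i$ to $\Gamma(V)$. The largest weight in $V_1$ is at most $1$, and the largest weight in $V_{i+1}$ is at most the average weight in $V_i$. These maxima add up to at most $2$, so $\Gamma(V)$ receives weight at most $4\epsilon Rs$ from outside $V$. Thus $Rm/4\le4\epsilon Rs$.
\end{proof}

We can now state the invariant of the levels. The estimates it refers to need not be tidy.

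\begin{definition}\label{def:good}
An estimate is \emph{$j$-good} if
\begin{enumerate}
\item[(G1)] at most $k/\tau_j$ nodes have $T_u>K\tau_j$;
\item[(G2)] $\sum_uA_u\le(j+4)ck$;
\item[(G3)] $\sum_u\min\{T_u,E\}\le2(j+1)Lk$; and
\item[(G4)] $\sum_u\min\{T_u,K\tau_j\}\le3(j+1)KLk$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:level}
Let $1\le j\le j^*$. If Bob has a $(j-1)$-good estimate $W$, then a message of $O(k/L)$ bits lets him compute a $j$-good estimate.
\end{lemma}
\begin{proof}
Let $\tau=\tau_j$, and take $J$, $\theta$, and $F_u$ from Lemma~\ref{lem:counters}. Note that $\theta\ge L^4\tau$. We use the $(2s,\epsilon)$-expander of Lemma~\ref{lem:crvw} with $s=\lceil L^4k/\tau\rceil$ and $\epsilon=L^{-5}$.

\medskip\noindent\emph{The message.}
Alice specifies the maps $F_u$ and sends, for each bucket, the sum of $F_u(Z_u)$ over its adjacent nodes. There are $(k/\tau)2^{O(\ell^3)}$ buckets, each with $J=\tau/\sqrt K$ integers of $O(L)$ bits. The constant hidden in $2^{O(\ell^3)}$ does not depend on $c_1$, so the total is $O(k/L)$ bits once $c_1$ is large enough.

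\medskip\noindent\emph{Bob's update.}
Let $G_u=F_u(Z_u)-F_u(W_u)$. For each bucket $b$, Bob computes the sum $Q_b$ of $G_u$ over its adjacent nodes. He \emph{accepts} a vector $Y$ at node $u$ if
\begin{equation}\label{eq:accept}
\big\|Q_b-\big(F_u(Y)-F_u(W_u)\big)\big\|_1\le\theta/2
\end{equation}
for more than half of the buckets $b$ of $u$. Let $V$ be the set of nodes $u$ where $W_u$ is not accepted. Bob finds a plan $Y$ that maximizes the number of accepted vectors at the nodes of $V$, and replaces $W_u$ with $Y_u$ for all $u\in V$.

\medskip\noindent\emph{Interference between nodes.}
Using the noise and bias of $W$, we give node $u$ the weight
\[
\omega_u=\min\Big\{1,\ \ \frac{16\,(A_u+\min\{T_u,E\})}{\theta}+\frac{[T_u>E]}{E^{0.2}}+\frac{L\,T_u}{K\tau}\Big\},
\]
where $[T_u>E]$ is $1$ if $T_u>E$ and $0$ otherwise. By (G2) and (G3), the first terms add up to $O(L^2k/\theta)\le k/\tau$. By (G3), the second terms add up to $O(L^2k/E^{1.2})\le k/\tau$. Since $\tau=L\tau_{j-1}$, (G4) shows that the third terms, truncated at $1$, add up to $O(L^3k/\tau)$. Hence $\sum_u\omega_u\le s$. By Lemma~\ref{lem:clear}, only $O(k/(L\tau))$ nodes are not clear.

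We claim that every set $I$ of nodes with total weight less than $1$ satisfies
\begin{equation}\label{eq:interference}
\Big\|\sum_{u\in I}G_u\Big\|_1\le\theta/4.
\end{equation}
Let $D_u$ be the vector $D$ of the shadow nearest to $W_u$, and let $I'=\{u\in I:T_u>E\}$. By Lemma~\ref{lem:counters}(a), the sum in Eq.~\eqref{eq:interference} differs from $\sum_{u\in I'}D_u$ by at most $2\sum_{u\in I}(A_u+\min\{T_u,E\})\le\theta/8$ in $\ell_1$ norm. The set $I'$ has fewer than $E^{0.2}$ nodes, and their biases add up to less than $K\tau/L$. By Lemma~\ref{lem:counters}(c,d),
\[
\Big\|\sum_{u\in I'}D_u\Big\|_2^2\ \le\ 2K\tau/L+E^{0.4}E^{0.6}\ \le\ 3K\tau/L.
\]
The $\ell_1$ norm of this sum is then at most $\sqrt{3JK\tau/L}=\tau K^{1/4}\sqrt{3/L}\le\theta/8$, which proves the claim.

The vector inside the norm in Eq.~\eqref{eq:accept} equals $F_u(Z_u)-F_u(Y)$ plus the sum of $G_{u'}$ over the other nodes $u'$ adjacent to $b$. If $u$ is clear, the latter sum has norm at most $\theta/4$ in more than half of the buckets of $u$. Since any two majorities intersect, a clear node $u$ has two properties:
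\begin{enumerate}
\item[(i)] every $Y$ with $\|F_u(Z_u)-F_u(Y)\|_1\le\theta/4$ is accepted; and
\item[(ii)] every accepted $Y$ has $\|F_u(Z_u)-F_u(Y)\|_1\le3\theta/4$. If such a $Y$ has noise at most $\theta/16$, then its bias is at most $K\tau$, by Lemma~\ref{lem:counters}(a,b).
\end{enumerate}

\medskip\noindent\emph{Few nodes are changed.}
Let $u$ be clear, with $A_u\le\theta/16$ and $T_u\le K\tau/L$. By Lemma~\ref{lem:counters}(a,c), we have $\|G_u\|_1\le\theta/8+\sqrt{3JK\tau/L}\le\theta/4$. So $W_u$ is accepted by (i). By (G1), at most $k/\tau_{j-1}$ nodes have $T_u>K\tau/L$. By (G2), only $O(Lk/\theta)$ nodes have $A_u>\theta/16$. Therefore
\[
|V|\ \le\ 2k/\tau_{j-1}\ \le\ 2Lk/E.
\]

\medskip\noindent\emph{The new estimate is $j$-good.}
By (S1), the total noise grows by at most $ck$, which gives (G2). The sum in (G3) grows by at most $E|V|\le2Lk$. In the sum of (G4), the only terms that can grow are those of the nodes of $V$ and of the nodes that had bias above $K\tau_{j-1}$. So it grows by at most $(3k/\tau_{j-1})K\tau_j=3KLk$.

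Finally, by (i) and (S2), the vectors of $Y^*$ are accepted at all the clear nodes except for at most $8ck/\theta$. Since Bob's plan is at least as good on $V$, all but $O(k/(L\tau))$ nodes hold an accepted vector after the update. By (ii), an accepted vector has bias above $K\tau$ only if its node is not clear or its noise exceeds $\theta/16$. This happens at $O(k/(L\tau))$ nodes, and (G1) follows.
\end{proof}

The noise has accumulated over the levels, because each of them uses a new plan. Bob can undo this on his own.

\begin{lemma}\label{lem:raise}
Suppose Bob has a tidy estimate with $\Phi_{E,1}\le25ck$. Then a message of $O(k)$ bits lets him compute a tidy estimate with $\Phi_{E^+,\rho_0}\le k$, where $E^+=\tau_{j^*}/L^3\in[E^{1.05},E^{1.1}]$ and $\rho_0=1/(KL^3)$.
\end{lemma}
\begin{proof}
The given estimate has total noise at most $4ck$, so it satisfies $\sum_u\min\{T_u,E\}\le29ck$. Since $\tau_0=E/L$ and $K\tau_0\ge E$, it is $0$-good. Applying Lemma~\ref{lem:level} at most $L$ times gives a $j^*$-good estimate $W$.

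Consider the metric $\mu(W',W'')=\sum_u\min\{H(W'_u,W''_u),K\tau_{j^*}\}$ on estimates. By (G2) and (G4), $\mu(W,Z)=O(KL^2k)$. Bob finds the tidy estimate $W'$ that minimizes $\mu(W',W)$. Then
\[
\mu(W',Z)\ \le\ \mu(W^*,W)+\mu(W,Z)\ \le\ ck+2\mu(W,Z)\ \le\ KL^3k.
\]
To conclude, note that $\Phi_{E^+,\rho_0}(W')=\rho_0\,\mu(W',Z)$, and that $E^{1.1}/L<\tau_{j^*}\le E^{1.1}$.
\end{proof}

\subsection{Recovering the targets}

\begin{theorem}\label{thm:selection}
In a selection problem with $E_0\le M\le k^{2/3}$, a message of $O(kL\ell^4)$ bits lets Bob recover all the targets.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:light} gives a tidy estimate with $\Phi_{E,1}\le25ck$ for $E=E_0$. While $E<M$, we apply Lemma~\ref{lem:raise} once and then Lemma~\ref{lem:double} $\log(1/\rho_0)=O(\ell^3)$ times. This restores the invariant for a cap $E^+\ge E^{1.05}$, at a cost of $O(kL\ell^3)$ bits. After $O(\ell)$ iterations we have $E\ge M$, so the invariant reads $\sum_uH(W_u,Z_u)\le25ck$. Lemma~\ref{lem:rs} corrects the remaining slots.
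\end{proof}

\section{The Protocol}\label{sec:protocol}

We now combine the previous sections into a \emph{phase}, which reduces the block length polynomially.

\begin{lemma}\label{lem:phase}
Let $L^8\le N<2n$ be a power of two, and let $S\le2N^{7/8}$ be as in Section~\ref{sec:parsing}. Suppose Bob has an $N$-draft. Then he can compute an $S$-draft from a message of
\begin{enumerate}
\item[(a)] $O(kL)$ bits, if $N\ge k^4$; or
\item[(b)] $O(kL\ell^4)$ bits, if $N\ge(2E_0)^8$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:header}, Bob learns the offsets with $O(kL)$ bits, and it suffices that he recovers the vectors $Z_u$. If $N\ge k^4$, then $k\le\Delta$, and this follows from Corollary~\ref{cor:smallk} and Lemma~\ref{lem:rs}.

Otherwise, in case (b), we have $E_0\le N^{1/8}/2\le M\le\sqrt k+1\le k^{2/3}$. The plans and shadows of Definition~\ref{def:plan} form a selection problem. Indeed, Lemma~\ref{lem:plans} gives (S1) and (S2), and Lemma~\ref{lem:header} gives (S4). For (S3), Bob runs a dynamic program over the nodes, whose state holds the last position used, the total penalty, and the number of nodes placed in $V$. The claim follows from Theorem~\ref{thm:selection}.
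\end{proof}

\begin{theorem}\label{thm:main}
Let $1\le k\le n$, and consider strings over an alphabet of size $n^{O(1)}$. There are two deterministic algorithms, running in time $n^{O(1)}$, with the following guarantee. Given $k$ and a string $x$ of length $n$, the first one computes a sketch of
\[
O\big(k\log n\cdot\min\{(\log\log n)^5,\ \log k+\log\log n\}\big)
\]
bits. Given the sketch and any string $y$ within edit distance $k$ of $x$, the second one outputs $x$.
\end{theorem}
\begin{proof}
Let $N$ be the power of two with $n\le N<2n$. Bob starts with an arbitrary string, which is an $N$-draft. We apply Lemma~\ref{lem:phase}(b) while $N\ge(2E_0)^8$. There are $O(\ell)$ such phases, which cost $O(kL\ell^5)$ bits in total. We then have $\log N=O(\ell^3)$, so $O(\ell^3)$ applications of Lemma~\ref{lem:halve} give a $1$-draft. Lemma~\ref{lem:rs} turns it into $x$.

For the other bound, we instead apply Lemma~\ref{lem:phase}(a) while $N\ge\max\{k^4,L^8\}$. This takes $O(\ell)$ phases and leaves $O(\log k+\ell)$ halvings, and each of these steps costs $O(kL)$ bits.

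In both cases, the sequence of steps and the sizes of the messages depend only on $n$ and $k$, and Alice computes every message from $x$ alone.
\end{proof}

The usual reduction~\cite{Bel15,CJLW22,Hae19} turns the sketch into a code.

\begin{corollary}\label{cor:codes}
For all $1\le k\le n$, there is a systematic binary code with $n$ message bits that corrects $k$ insertions, deletions, and substitutions, and whose redundancy satisfies the bound of Theorem~\ref{thm:main}. It is encoded and decoded in deterministic polynomial time.
\end{corollary}
\begin{proof}
Schulman and Zuckerman~\cite{SZ99} give binary codes of constant rate that correct a constant fraction of edits in polynomial time. We compute the sketch of the message $x$ for distance $2k$ (if $2k>n$, we use $x$ itself). We pad it to a fixed length that is at least a large multiple of $k$, encode it with their code, and append the result to $x$. The first $n$ received symbols are within edit distance $2k$ of $x$, and the others are within edit distance $2k$ of the encoded sketch. The decoder recovers first the sketch and then $x$.
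\end{proof}

\section{Conclusions}

The efficient deterministic protocols known so far locate the errors once per halving of the block length. We have shown that it is enough to locate them $(\log\log n)^{O(1)}$ times. A locally-consistent parsing lets Bob skip many halvings once he has an approximate alignment. He can find that alignment cheaply because the only large errors he must rule out are differences between two parts of $x$, which Alice can enumerate and test in advance. For $k\le n^{1-\Omega(1)}$, determinism and polynomial time together therefore cost at most a factor $O((\log\log n)^5)$ in the size of the sketch.

\paragraph{Future work.}
We leave the following questions open.
\begin{itemize}
\item Can the size be reduced to $O(k\log n)$? Three of our five factors $\log\log n$ come from the degree of the explicit expanders. The other two come from the phases and from the successive caps.
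\item Can $\log n$ be replaced by $\log(n/k)$ for all $k$? This would require tables that work for most shadows, since Alice could no longer afford to handle all of them.
\item Our running time is a large polynomial, because Alice tests all the pairs of shadows. It would be useful to have a sketch of similar size that can be computed in near-linear time.
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{AMS99} N.~Alon, Y.~Matias, and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58(1), 1999.

\bibitem{AGLP89} B.~Awerbuch, A.~V. Goldberg, M.~Luby, and S.~A. Plotkin. Network decomposition and locality in distributed computation. In \emph{Proc. FOCS}, 1989.

\bibitem{Bel15} D.~Belazzougui. Efficient deterministic single round document exchange for edit distance. arXiv:1511.09229, 2015.

\bibitem{BZ16} D.~Belazzougui and Q.~Zhang. Edit distance: Sketching, streaming, and document exchange. In \emph{Proc. FOCS}, 2016.

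\bibitem{BGIKS08} R.~Berinde, A.~C. Gilbert, P.~Indyk, H.~Karloff, and M.~J. Strauss. Combining geometry and combinatorics: A unified approach to sparse signal recovery. In \emph{Proc. Allerton}, 2008. arXiv:0804.4666.

\bibitem{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. In \emph{Proc. STOC}, 2002.

\bibitem{CCF04} M.~Charikar, K.~Chen, and M.~Farach-Colton. Finding frequent items in data streams. \emph{Theor. Comput. Sci.} 312(1), 2004.

\bibitem{CJLW22} K.~Cheng, Z.~Jin, X.~Li, and K.~Wu. Deterministic document exchange protocols and almost optimal binary codes for edit errors. \emph{J. ACM} 69(6), 2022. Theorem numbers refer to arXiv:1804.05776.

\bibitem{CEKNP21} A.~R. Christiansen, M.~B. Ettienne, T.~Kociumaka, G.~Navarro, and N.~Prezza. Optimal-time dictionary-compressed indexes. \emph{ACM Trans. Algorithms} 17(1), 2021. arXiv:1811.12779.

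\bibitem{CPSV00} G.~Cormode, M.~Paterson, S.~C. Sahinalp, and U.~Vishkin. Communication complexity of document exchange. In \emph{Proc. SODA}, 2000.

\bibitem{FW65} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.} 16(1), 1965.

\bibitem{GSY26} R.~Gabrys, S.~Singhvi, and E.~Yaakobi. Making every edit count: Efficient binary edit correction at the Gilbert--Varshamov bound. arXiv:2611.04023, 2026.

\bibitem{Hae19} B.~Haeupler. Optimal document exchange and new codes for insertions and deletions. In \emph{Proc. FOCS}, 2019. arXiv:1804.03604.

\bibitem{HS21} B.~Haeupler and A.~Shahrasbi. Synchronization strings and codes for insertions and deletions---a survey. \emph{IEEE Trans. Inf. Theory} 67(6), 2021.

\bibitem{IMS05} U.~Irmak, S.~Mihaylov, and T.~Suel. Improved single-round protocols for remote file synchronization. In \emph{Proc. INFOCOM}, 2005.

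\bibitem{Jow12} H.~Jowhari. Efficient communication protocols for deciding edit distance. In \emph{Proc. ESA}, 2012.

\bibitem{KR87} R.~M. Karp and M.~O. Rabin. Efficient randomized pattern-matching algorithms. \emph{IBM J. Res. Dev.} 31(2), 1987.

\bibitem{KK19} D.~Kempa and T.~Kociumaka. String synchronizing sets: Sublinear-time BWT construction and optimal LCE data structure. In \emph{Proc. STOC}, 2019.

\bibitem{MSU97} K.~Mehlhorn, R.~Sundar, and C.~Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica} 17(2), 1997.

\bibitem{Orl91} A.~Orlitsky. Interactive communication: Balanced distributions, correlated files, and average-case complexity. In \emph{Proc. FOCS}, 1991.

\bibitem{SV94} S.~C. Sahinalp and U.~Vishkin. Symmetry breaking for suffix tree construction. In \emph{Proc. STOC}, 1994.

\bibitem{SZ99} L.~J. Schulman and D.~Zuckerman. Asymptotically good codes correcting insertions, deletions, and transpositions. \emph{IEEE Trans. Inf. Theory} 45(7), 1999.

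\bibitem{SGB20} J.~Sima, R.~Gabrys, and J.~Bruck. Optimal systematic $t$-deletion correcting codes. In \emph{Proc. ISIT}, 2020.

\end{thebibliography}

\end{document}
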